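# Global exact controllability of semilinear wave equations in the geometric control time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing equation $y_{tt}-\Delta y+|y|^{q-1}y=1_\omega u$ is exactly controllable between arbitrary finite-energy states in every time larger than the geometric control time of $\omega$. This holds for all $q>1$ in dimensions one and two, and for $1<q\le5$ in dimension three. It solves the uniform-time controllability problem of Dehman, Lebeau and Zuazua for these nonlinearities. In every dimension we also treat the focusing nonlinearity $-y\log^r(2+|y|)$ up to the sharp exponent $r=2$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a smooth bounded domain and let $\Box=\partial_t^2-\Delta$. We consider
$$\Box y+f(y)=1_\omega u,\qquad y|_{\partial\Omega}=0,\tag{1}$$
with state $y[t]=(y(t),y_t(t))\in\mathcal H=H_0^1\times L^2$. A *trajectory* is a solution with $y[\cdot]\in C_t\mathcal H$, $f(y)\in L^1_tL^2_x$ and $u\in L^2_{t,x}$.

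For $n\ge2$ we assume, as in [BLR], that lines have no contact of infinite order with $\partial\Omega$. The set $\omega$ is relatively open in $\overline\Omega$ and satisfies the geometric control condition:

**(GCC)** Every generalized ray of length $T_0$ meets $\omega$.

For $n=1$ we take $\Omega=(0,\ell)$, $\omega=(l_1,l_2)$ with $0<l_1<l_2<\ell$, and $T_0=2\max(l_1,\ell-l_2)$. In both cases the linear wave equation is exactly controllable in $\mathcal H$, with $L^2$ controls, in every time $T>T_0$ [BLR].

### Previous results

Our starting point is the paper of Cui, Lu and Zhou [CLZ]. They obtain large-data null controllability under GCC for certain Lipschitz dampings, and small-data results for quasilinear equations. The superlinear large-data problem, which they review, stood as follows.

* **Time depending on the data.** Dehman, Lebeau and Zuazua [DLZ] controlled defocusing subcritical equations in a time depending on the size of the data. Joly and Laurent [JL] did so under GCC for analytic or generic $f$.
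* **Restricted data.** Dehman and Lebeau [DL] reached the linear control time when the low frequencies of the data are small. Laurent [La] treated the quintic equation on compact manifolds, for data small in a weak norm, under a condition stronger than GCC.
* **Almost linear growth.** Zuazua [Z] controlled all data in fixed time when $n=1$ and $f(s)=o(|s|\log^2|s|)$; see also [CKL]. For $n\ge2$, the known results require geometry of multiplier type and stop at the logarithmic exponent $3/2$ [FYZ, DZZ, CLM].

Coron, Krieger and Xiang [CKX] list uniform-time global controllability of semilinear waves as a longstanding open problem, and attribute it to [DLZ].

### Results

Fix an exponent $p$ with
$$1<p<\infty\ \ (n\le2),\qquad p=5\ \ (n=3),\qquad 1<p<\tfrac n{n-2}\ \ (n\ge4).$$
Our hypothesis on $f\in C^1(\mathbb R)$ is that, modulo affine functions, it has an odd nonlinear scaling limit at infinity.

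**(H)** There are $A_j\to\infty$, $\lambda_j\to\infty$ and $b_j\in\mathbb R$ such that
$$F_j(s)=\lambda_j^{-1}\big(f(A_js)-f(0)-b_js\big)$$
satisfies $|F_j'(s)|\le C(|s|^{-1/2}+|s|^{p-1})$ uniformly in $j$, and converges pointwise to an odd function $F$ that is not linear.

No sign condition is imposed.

**Theorem 1.** *Assume (H) and let $T>T_0$. Given any two trajectories $y^-,y^+$ of (1) on a time interval of length $T$, there is a trajectory on that interval with the initial state of $y^-$ and the final state of $y^+$.*

Thus blow-up is the only obstruction to controllability.

**Corollary 2.** *For every $T>T_0$, equation (1) can be steered from any state in $\mathcal H$ to any other in time $T$ in each of the following cases.*

1. *$f(s)=|s|^{q-1}s$ with $1<q\le p$. This includes the cubic and the energy-critical quintic equations in dimension three.*
2. *$f(s)=s\log^r(2+|s|)$ with $r>0$, or $f(s)=-s\log^r(2+|s|)$ with $0<r\le2$, in any dimension.*

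The bound $r\le2$ is sharp when $\overline\omega\ne\overline\Omega$. For $r>2$, large data that are constant on a ball away from $\omega$ blow up before the control can reach them, as in [Z]. We do not estimate the cost of the control, and we do not treat nonlinearities depending on $y_t$.

### Method

A sparse family of large, rapidly oscillating waves $W$ can have mean zero while $f(y+W)-f(y)$ has a prescribed mean, almost independent of $y$. This mean acts as an additional force outside $\omega$.

Gaussian beams produce forces spread along rays (§6). Those forces sustain a second family of waves, whose head-on collisions produce forces localized at points (§7). In effect we then control a whole time slab. A fixed point argument that is stable under these substitutions gives exact controllability (§§3–4).

The use of large auxiliary solutions is inspired by Coron's return method [C]. The successive enlargement of the control space is inspired by Agrachev and Sarychev [AS]. The generation of a mean field by oscillations is known in nonlinear optics as rectification.

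## 2. Preliminaries

Let $I=(-T/2,T/2)$ and $Q=I\times\Omega$. Set
$$X=L^p(I;L^{2p}),\qquad Y=L^1(I;L^2),\qquad \mathcal V_0=\{1_\omega u:u\in L^2(Q)\}.$$
Let $\mathcal E$ be the space of $y$ with $y[\cdot]\in C(\overline I;\mathcal H)$ and $\Box y\in Y$, normed by $\|y[-T/2]\|_{\mathcal H}+\|\Box y\|_Y$. Let $\mathcal E_0$ be the subspace where $y[\pm T/2]=0$.

The embedding $\mathcal E\subset L^2(Q)$ is compact. For $n\ne3$, so is $\mathcal E\subset X$. For $n=3$, the Strichartz estimate of [BSS] and interpolation give continuous embeddings
$$\mathcal E\subset L^4L^{12}\cap L^\infty L^6\subset L^8(Q)\cap X.\tag{2}$$

Hypothesis (H) implies $|f'(s)|\le C(1+|s|)^{p-1}$. Hence $f:X\to Y$ is $C^1$ and Lipschitz on bounded sets.

Put $D(s,t)=F(s+t)-F(s)-F(t)$, and define $D_j$ from $F_j$ in the same way. The $F_j$ vanish at $0$ and are uniformly $\frac12$-Hölder on bounded sets. Together with the derivative bound for large $s$, this gives, for bounded $t$ and all $s$,
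$$|F_j(t)|\le C|t|^{1/2},\qquad |D_j(s,t)|\le C|t|^{1/4}(|s|^{1/4}+|s|^p).\tag{3}$$
The same bounds hold for $F$ and $D$. Also, $|F_j(t)-F(t)|/|t|^{1/4}\to0$ uniformly on bounded sets. Since $F$ is continuous and not linear, we can fix $a_\pm\in\mathbb R$ with
$$D(a_+,a_-)\ne0.\tag{4}$$

**Proof of Corollary 2 from Theorem 1.** For powers, (H) holds with $\lambda_j=A_j^q$ and $b_j=0$.

For $f(s)=\pm s\log^r(2+|s|)$, put $L_j(s)=\log(2+A_j|s|)$, $\lambda_j=A_jL_j(1)^{r-1}$ and $b_j=\pm A_jL_j(1)^r$. We have $|L_j(s)-L_j(1)|\le|\log|s||$ and $L_j\ge\log2$. Hence $|F_j'(s)|\le C(1+|\log|s||)^{r+2}$, and $F_j(s)\to\pm rs\log|s|$. So (H) holds.

It remains to know that uncontrolled solutions are global. In the defocusing subcritical cases this follows from the local theory and conservation of energy. For the quintic equation it is the theorem of [BLP].

In the focusing logarithmic case, let $a=2+\|y(t)\|_2$ and $b=2+\|y[t]\|_{\mathcal H}$. Conservation of energy gives $b^2\le C+C\int y^2\log^2(2+|y|)$. Split the integral at $|y|=b^K$. For large $K$, the part where $|y|>b^K$ is bounded, by Sobolev's inequality. Thus $b\le Ca\log b$, and so $|a'|\le b\le Ca\log a$. This excludes blow-up. ∎

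## 3. A stable fixed point formulation

Fix a slab $\Pi=\{(t,x)\in Q:|t-\mathfrak t(x)|<\tau\}$, where $\mathfrak t$ is smooth and $|\mathfrak t|+\tau<T/2$. It will be specified later, with $\mathfrak t=0$ when $n\ge2$. Let $Y_\Pi$ consist of the elements of $Y$ vanishing outside $\Pi$.

Take a smooth $\chi_0$ equal to $0$ below $\Pi$ and to $1$ above it. Put
$$\bar y=(1-\chi_0)y^-+\chi_0y^+,\qquad V=f'(\bar y).$$
Then $\bar y$ has the required end states, and $\Box\bar y+f(\bar y)\in\mathcal V_0+Y_\Pi$.

**Lemma 3.** *There are $\mathbf g=(g_1,\dots,g_d)\in Y_\Pi^d$ and a bounded linear map $S=(S_0,S_1):Y\to\mathcal E_0\times\mathbb R^d$ such that*
$$(\Box+V)S_0g-g-(S_1g)\cdot\mathbf g\in\mathcal V_0\qquad(g\in Y).\tag{5}$$
*If a bounded sequence in $Y$ tends to $0$ in $L^1(Q)$, its image under $S$ tends to $0$ in $L^2(Q)\times\mathbb R^d$.*

*Proof.* We have $V\in L^{p'}L^{2p'}$, so multiplication by $V$ maps $X$ to $Y$. It is compact from $\mathcal E$ to $Y$, by approximation of $V$ by bounded functions.

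Let $P_Vg$ solve $(\Box+V)z=g$ with zero initial state. Subdividing $I$ shows that $P_V:Y\to\mathcal E$ is bounded. Let $\Lambda_Vg$ be the final state of $P_Vg$. Since
$$P_V=P_0-P_VVP_0,\tag{6}$$
the operator $\Lambda_V-\Lambda_0$ is compact. By linear controllability, $\Lambda_0$ has a bounded right inverse with values in $(\mathcal V_0,\|\cdot\|_{L^2})$. Hence $\Lambda_V\mathcal V_0$ has finite codimension.

Also $\Lambda_VY_\Pi=\mathcal H$: solve the homogeneous equation backward from a given state and multiply by $\chi_0$. So we can choose $\mathbf g$ such that $(u,\xi)\mapsto\Lambda_V(u+\xi\cdot\mathbf g)$ maps $\mathcal V_0\times\mathbb R^d$ onto $\mathcal H$. With a bounded right inverse $(R_0,R_1)$, set
$$S_1g=-R_1\Lambda_Vg,\qquad S_0g=P_V\big(g-R_0\Lambda_Vg+(S_1g)\cdot\mathbf g\big).$$

For a sequence as in the last assertion, testing against Dirichlet eigenfunctions shows that its images under $P_0$ tend to $0$ in $L^2(Q)$, and those under $\Lambda_0$ tend weakly to $0$. By (6) the same holds for $P_V$ and $\Lambda_V$. The assertion follows because $P_V$ is compact into $L^2(Q)$. ∎

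Let $Z=X\times\mathbb R^d$, and let $B_\rho$ be its closed ball of radius $\rho$.

**Definition.** A linear space $\mathcal V$ with $\mathcal V_0\subset\mathcal V\subset Y$ is *sufficient* if there exist

* Lipschitz maps $w:\mathbb R^d\to\mathcal E_0$ and $v:\mathbb R^d\to\mathcal V$, with ranges in finite-dimensional subspaces,
* a nonempty bounded closed convex set $\mathcal C\subset Z$ and a number $\rho>0$,

such that $\Theta(\mathcal C)+B_\rho\subset\mathcal C$, where
$$\Theta(z,\xi)=S\big[v(\xi)-\xi\cdot\mathbf g+Vz-\Box(\bar y+w(\xi))-f(\bar y+w(\xi)+z)\big].$$

The map $\Theta:\mathcal C\to\mathcal E\times\mathbb R^d$ is always bounded and Lipschitz.

**Lemma 4.**

1. *$\mathcal V_0+Y_\Pi$ is sufficient.*
2. *If the closure of $\mathcal V$ in $Y$ is sufficient, so is $\mathcal V$.*
3. *If $\mathcal V_0$ is sufficient, the conclusion of Theorem 1 holds.*

*Proof.* (1) Take $w=0$ and $v(\xi)=\Box\bar y+f(\bar y)+\xi\cdot\mathbf g$. Then
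$$\Theta(z,\xi)=-S[f(\bar y+z)-f(\bar y)-Vz]=o(\|z\|_X),$$
so a small ball serves as $\mathcal C$.

(2) Approximate a basis of the span of the range of $v$ by elements of $\mathcal V$, closely enough that $\Theta$ changes by less than $\rho/2$ on $\mathcal C$.

(3) Let $\mathcal K$ be the closed convex hull of $\Theta(\mathcal C)$ in $L^2(Q)\times\mathbb R^d$. It is compact. It lies in $\mathcal C$, because $\mathcal C$ is weakly compact in $Z$.

The first components of $\mathcal K$ are bounded in $L^\infty H^1_0$, hence in $L^q(Q)$ for some $q>p$. On $\mathcal K$, convergence in $L^2$ therefore implies convergence in $L^p(Q)$. So the bracket defining $\Theta$ is continuous into $L^1(Q)$, and it is bounded in $Y$. By Lemma 3, $\Theta:\mathcal K\to\mathcal K$ is continuous.

Schauder's theorem gives a fixed point $(z,\xi)$, with $z\in\mathcal E_0$. By (5), $y=\bar y+w(\xi)+z$ satisfies $\Box y+f(y)\in\mathcal V_0$. It has the same end states as $\bar y$. ∎

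## 4. Forces produced by oscillations

An *atom* for $\mathcal V$ is a pair $(w,e)\in\mathcal E_0\times L^\infty(Q)$ with $\Box w-e\in\mathcal V$. We write $r=|w|+|e|$.

**Definition.** $\mathcal V$ *produces* $h$ if there are finite positive measures $\mu_k$ on measurably parametrized families of atoms for $\mathcal V$, a constant $C$, and numbers $\delta_k\to0$, such that:

* **(A1)** $r\le C$ and $\|r\|_{L^1(Q)}\le\delta_k$ for $\mu_k$-almost every atom;
* **(A2)** $\int r^{1/4}d\mu_k\le C$ almost everywhere in $Q$;
* **(A3)** $\int w\,d\mu_k=\int e\,d\mu_k=0$;
* **(A4)** $h_k:=\int F(w)\,d\mu_k\to h$ in distributions.

By (3), the $h_k$ are bounded in $L^\infty$. Conditions (A1)–(A3) are preserved by convex combinations. By Mazur's lemma, we may therefore assume when using the definition that $h_k\to h$ strongly in $L^2(Q)$.

**Lemma 5.** *Suppose that $\mathcal V$ produces $h$, and let $R,\eta>0$. There is $M$ with the following property.*

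*For every $\mathcal K\subset\{\|\zeta\|_X\le R\}$ that is precompact in $L^2(Q)$, there is a Lipschitz family $(W_\alpha,E_\alpha)_{\alpha\in\mathbb R}$ in a finite-dimensional space of atoms for $\mathcal V$ such that*
$$\big\|S[E_\alpha+f(\zeta+W_\alpha)-f(\zeta)+\alpha h]\big\|_Z\le\eta\qquad(\zeta\in\mathcal K,\ |\alpha|\le R).\tag{7}$$
*The family vanishes at $\alpha=0$ and is $M$-Lipschitz as a map into $X\times Y$.*

It is essential that $M$ does not depend on $\mathcal K$.

*Proof.* We choose integers $L$, $j$, $k$ in that order, and write $A=A_j$, $\lambda=\lambda_j\ge1$.

**Step 1: a sparse random sum.** For $N$ large depending on $k$, take $LN$ independent atoms $(w_i,e_i)$. Each has law $\frac R{\lambda LN}\mu_k$, completed to a probability by a mass at the zero atom. Divide them into $L$ groups of size $N$. For $i$ in group $l\in\{1,\dots,L\}$, put
$$\beta_i(\alpha)=-\operatorname{sgn}(\alpha)\min\{1,(L|\alpha|/R-l+1)_+\}.$$
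Define
$$(W_\alpha,E_\alpha)=A\sum_i\beta_i(\alpha)(w_i,e_i),\qquad \Sigma=\sum_ir_i.$$
For every $q\ge1/4$ we have, almost everywhere in $Q$,
$$\sum_i\mathbb E\,r_i^q\le C_q/\lambda,\qquad \mathbb E\,\Sigma^q\le C_q/\lambda,\tag{8}$$
with constants independent of $L,j,k$. The first bound follows from (A1)–(A2). The second follows by subadditivity for $q\le1$ and by expansion and independence for integer $q$. For other $q$, use $\Sigma^q\le\Sigma+\Sigma^{\lceil q\rceil}$.

**Step 2: the mean.** Let $G=E_\alpha+f(\zeta+W_\alpha)-f(\zeta)$ and $s_i=\zeta/A+\sum_{i'\le i}\beta_{i'}w_{i'}$. By (A3) the linear terms have mean zero. Telescoping gives
$$\mathbb EG=\lambda\sum_i\mathbb EF_j(\beta_iw_i)+\lambda\sum_i\mathbb ED_j(s_{i-1},\beta_iw_i).$$
By independence, (3) and (8), the second term is bounded by
$$C\big(|\zeta/A|^{1/4}+|\zeta/A|^p+\lambda^{-1}\big).$$
This tends to $0$ in $Y$ as $j\to\infty$, uniformly for $\|\zeta\|_X\le R$.

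In the first term, a group with coefficient $\beta$ contributes $\frac RL\int F_j(\beta w)\,d\mu_k$. Exactly $\lfloor L|\alpha|/R\rfloor$ groups have $|\beta|=1$, and at most one other has $\beta\ne0$. Since $F$ is odd, the first term equals $-\alpha h_k+O(1/L)+o_{j\to\infty}(1)$ in $L^\infty$, uniformly in $k$.

Put $\eta'=\eta/(5\|S\|_{Y\to Z})$. We now fix $L$ and $j$ so that, for all large $k$,
$$\|\mathbb EG+\alpha h\|_Y\le\eta'\qquad(\|\zeta\|_X\le R,\ |\alpha|\le R).\tag{9}$$
By (8), there is $C_1$ independent of $k$ such that the event $\mathcal A_k=\{\|\Sigma\|_{L^{4p}(Q)}\le C_1\}$ has probability at least $1/2$. On this event the family is $M$-Lipschitz into $X\times Y$, with $M=CALC_1/R$.

**Step 3: reduction to finitely many points.** Let $f_K(s)=f(\max(-K,\min(s,K)))$. Define $G^K$ as $G$, with $f_K$ in place of $f$. Then
$$|G-G^K|\le CA\Sigma\,(1+|\zeta|+A\Sigma)^{p-1}1_{\{|\zeta|+A\Sigma>K\}}.$$
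The inequalities of Hölder and Chebyshev give
$$\|G-G^K\|_Y\le C_AK^{-1/(4p)}(1+\|\Sigma\|_{L^{4p}})^{p+1}.$$
Fix $K$, independently of $k$, so that the right side is at most $\eta'$ both on $\mathcal A_k$ and in expectation.

On $\mathcal A_k$, the map $(\zeta,\alpha)\mapsto G^K+\alpha h$ is Lipschitz from $L^2(Q)\times\mathbb R$ to $Y$, uniformly in $k$. So its values on $\mathcal K\times[-R,R]$ are within $\eta'$ of its values on a finite net independent of $k$. In view of (9), it suffices to prove that for each fixed $(\zeta,\alpha)$,
$$S(G^K-\mathbb EG^K)\to0\quad\text{in }Z\text{ in probability as }k\to\infty.\tag{10}$$
Indeed, for large $k$ some outcome in $\mathcal A_k$ then makes this term at most $\eta/5$ at every net point. The five errors add up to at most $\eta$.

**Step 4: fluctuations.** Reveal the atoms one at a time, and write $G^K-\mathbb EG^K=\sum_id_i$ as a sum of martingale differences. Since $f_K$ is Lipschitz, $|d_i|\le C\tilde r_i$, where $\tilde r_i=r_i+\mathbb Er_i$.

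We have $\tilde r_i\le C$ and $\|\tilde r_i\|_1\le2\delta_k$. All moments of $\tilde\Sigma=\sum\tilde r_i$ are bounded, uniformly on $Q$ and in $k$. By Cauchy–Schwarz, for $\varphi\in L^2(Q)$,
$$\sum_i\|d_i\|_2^2\le C\int_Q\tilde\Sigma,\qquad \sum_i\langle d_i,\varphi\rangle^2\le C\delta_k\int_Q\tilde\Sigma\varphi^2.\tag{11}$$
By orthogonality, $\mathbb E\|\sum d_i\|_2^2\le C$ and $\mathbb E\langle\sum d_i,\varphi\rangle^2\to0$. A compact operator on $L^2(Q)$ is a norm limit of finite-rank operators. This proves (10) for $n\ne3$, and for the component $S_1$ in every dimension.

**Step 5: the critical norm when $n=3$.** We use a form of Lieb's inequality [Li], with Rumin's proof [Ru]. Suppose that $u_i\in\dot H^1(\mathbb R^3)$ satisfy $\sum\langle u_i,\phi\rangle_{\dot H^1}^2\le\varkappa\|\phi\|_{\dot H^1}^2$ for all $\phi$. Then $\varrho=\sum u_i^2$ satisfies
$$\int\varrho^3\le C\varkappa^2\sum\|\nabla u_i\|_2^2.\tag{12}$$
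To see this, split $u_i$ at frequency $\mu$. The hypothesis gives $\sum|u_i^{\le\mu}(x)|^2\le C\varkappa\mu$. Therefore
$$\sum\|\nabla u_i\|_2^2=\int_0^\infty2\mu\sum\|u_i^{>\mu}\|_2^2\,d\mu\ge\iint2\mu\big(\sqrt\varrho-\sqrt{C\varkappa\mu}\big)_+^2\,d\mu\,dx=c\varkappa^{-2}\int\varrho^3.$$

Write $d_i=d_i'+d_i''$ with $d_i'=d_i1_{\{\tilde\Sigma\le\delta_k^{-1/2}\}}$. Set $\sigma'=(\sum|S_0d_i'|^2)^{1/2}$, and define $\sigma''$ likewise. By (2) and Minkowski's inequality,
$$\|\sigma''\|_{L^8}^2\le C\delta_k^{1/2}\int_Q\tilde\Sigma^2,\qquad\|\sigma'\|_{L^4L^{12}}^2\le C\int_Q\tilde\Sigma.$$
The maps $g\mapsto S_0g(t)$ are uniformly bounded from $L^2(Q)$ to $H_0^1$. By (11) and duality, (12) applies to $u_i=S_0d_i'(t)$ with $\varkappa=C\delta_k^{1/2}$. It gives
$$\|\sigma'\|_{L^\infty L^6}^6\le C\delta_k\int_Q\tilde\Sigma.$$
By interpolation, $\mathbb E(\|\sigma'\|_{L^8}^8+\|\sigma''\|_{L^8}^8)\to0$.

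Burkholder's square function inequality, applied at almost every point of $Q$, now gives $\mathbb E\|S_0\sum d_i\|_{L^8}^8\to0$. Finally,
$$\|z\|_X\le\|z\|_{L^4L^{12}}^{3/5}\|z\|_{L^8}^{2/5},$$
and $S_0\sum d_i$ is bounded in mean square in $L^4L^{12}$. This proves (10). ∎

**Proposition 6.** *If $\mathcal V\supset\mathcal V_0$ produces $h$ and $\mathcal V+\mathbb Rh$ is sufficient, then $\mathcal V$ is sufficient.*

*Proof.* Write the data for $\mathcal V+\mathbb Rh$ as $w(\xi)$, $v(\xi)+\alpha(\xi)h$, $\mathcal C$ and $\rho$, where $v$ and $\alpha$ are Lipschitz and $v$ takes values in $\mathcal V$. Put $\zeta=\bar y+w(\xi)+z$. Choose $R$ bounding $\|\zeta\|_X$ and $|\alpha|$ on $\mathcal C$, and let $M$ be given by Lemma 5 for $\eta=\rho/4$.

For a family as in that lemma, use the new data $w+W_\alpha$ and $v+\Box W_\alpha-E_\alpha$, with $\alpha=\alpha(\xi)$. The second takes values in $\mathcal V$. The associated map is
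$$\Theta'=\Theta-S[E_\alpha+f(\zeta+W_\alpha)-f(\zeta)+\alpha h].$$
There is $M'\ge1$, depending on the family only through $M$, such that $\Theta$ and $\Theta'$ map $\mathcal C$ into the ball of radius $M'$ in $\mathcal E\times\mathbb R^d$ and are $M'$-Lipschitz for the norm of $Z$. Define the convex set
$$\mathcal C_0=\{\mathbf z:\ \|\mathbf z\|_{\mathcal E\times\mathbb R^d}\le M',\ \ \mathbf z+B_{\rho/2}\subset\mathcal C\}.$$
It contains $\Theta(\mathcal C)$. The functions $\zeta$ associated with $\mathcal C_0$ form a precompact set $\mathcal K\subset L^2(Q)$. We now choose the family for this $\mathcal K$, so that $\|\Theta'-\Theta\|_Z\le\rho/4$ on $\mathcal C_0$.

Let $\rho'=\rho/(4M')$, and let $\mathcal C'\subset\mathcal C$ be the closure of $\mathcal C_0+B_{\rho'}$ in $Z$. Every point of $\Theta'(\mathcal C')$ has distance at most $\rho/2$ from $\Theta(\mathcal C)$, and so belongs to $\mathcal C_0$. Hence $\Theta'(\mathcal C')+B_{\rho'}\subset\mathcal C'$. ∎

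Let $\mathcal V_{i+1}$ be the closed span in $Y$ of $\mathcal V_i$ and all functions that $\mathcal V_i$ produces. Sufficiency involves only finitely many elements of a space. So by Lemma 4(2) and repeated use of Proposition 6, if $\mathcal V_{i+1}$ is sufficient then so is $\mathcal V_i$. By Lemma 4, **Theorem 1 follows once we find a slab with**
$$Y_\Pi\subset\overline{\textstyle\bigcup_i\mathcal V_i}.\tag{13}$$

## 5. Choice of rays

In §§5–7 we assume $n\ge2$. Fix $T_1\in(T_0,T)$, and set $\tau=(T-T_1)/4$ and $\Pi=(-\tau,\tau)\times\Omega$.

For $\sigma=(x,\theta)\in\Omega\times S^{n-1}$, let $\gamma(s,\sigma)$ be the unit-speed generalized ray with initial point $x$ and direction $\theta$. It depends continuously on $(s,\sigma)$ [BLR]. For almost every $\sigma$ it is *regular*: it is a broken line with transversal reflections, finitely many in each bounded time interval. The billiard flow preserves the Liouville measure $d\sigma=dx\,d\theta$ [CFS, Ch. 6].

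**Lemma 7.** *For almost every $x\in\Omega\setminus\omega$ there are a regular ray with $\gamma(0)=x$ and times $-T_1/2<s_-<0<s_+<T_1/2$ such that $\gamma(s_\pm)\in\omega\cap\Omega$ and*
$$\gamma(s)\ne\gamma(-s)\quad\text{for }0<s\le\min(|s_-|,s_+).\tag{14}$$

*Proof.* Let $\mathcal O_x$ be the open set of directions whose ray meets $\omega$ at a time in $(0,T_1/2)$. By GCC, $\mathcal O_x\cup(-\mathcal O_x)=S^{n-1}$. The sphere is connected, so $\mathcal O_x\cap(-\mathcal O_x)$ is a nonempty open set.

Call a regular $\sigma$ *bad* if $\gamma(s)=\gamma(-s)$ for some $s>0$ such that $2s$ is not a period of $\gamma$. On a fixed regular ray, the times at which the flow is at a bad point are midpoints $(a+b)/2$, where $a\ne b$, $\gamma(a)=\gamma(b)$, and $a-b$ is not a period.

Each pair of straight segments of the ray gives at most one such midpoint. This is clear if they meet in at most one point. If they overlap with opposite directions, $a+b$ is constant. If they overlap with the same direction, $a-b$ is zero or a period. Thus each orbit is bad at only countably many times. By invariance of $d\sigma$ and Fubini's theorem, the bad set is null.

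For almost every $x$ we can therefore choose $\theta\in\mathcal O_x\cap(-\mathcal O_x)$ with $(x,\theta)$ regular and not bad. Choose $s_\pm$ just beyond the first forward and backward entrance times into $\omega$. The ray avoids $\omega$ between those entrance times. If it is periodic, we can thus arrange that $s_+-s_-$ is less than its least period. Then (14) holds. ∎

Fix such a ray, with initial condition $(x_*,\theta_*)$, and let $J=[s_-,s_+]$. On a small compact neighborhood $\mathcal U$ of $(x_*,\theta_*)$, the same properties hold on $J$, and the reflection times depend smoothly on $\sigma$.

Choose $\beta\in C_c^\infty((s_-,s_+))$ with $\beta=1$ near $0$. We require that $\gamma(s,\sigma)$ lie in a fixed compact subset of $\omega\cap\Omega$ whenever $s\in J$, $\sigma\in\mathcal U$ and $\beta(s)\ne1$.

## 6. Forces along rays

**Proposition 8.** *There is a bounded real weight $m(s,\sigma)$ on $J\times\mathcal U$, smooth up to the ends of each straight segment, with $m(0,\sigma)=1$ and the following property. For every bounded measurable $c$ on $[-2\tau,2\tau]\times\mathcal U$, the functions $\mathcal L_\pm c$ defined by*
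$$\int_Q\varphi\,\mathcal L_\pm c=\int c(t_0,\sigma)\int_Jm(s,\sigma)\,\varphi(t_0\pm s,\gamma(s,\sigma))\,ds\,dt_0\,d\sigma$$
*belong to $\mathcal V_1$.*

These functions are bounded, by invariance of $d\sigma$.

*Proof.* The space $\mathcal V_1$ is linear and invariant under $t\mapsto-t$. So it suffices to treat $\mathcal L_+c$ with $c\ge0$.

**The profile.** Consider the periodic step function taking the values $a_++a_-$, $-a_+$ and $-a_-$ on three equal intervals. It has mean zero, while its composition with $F$ has nonzero mean by (4). Passing to a Fejér mean, we find finitely many $z_l\in\mathbb C$, $l\ge1$, such that
$$H(r)=\frac1{2\pi}\int_0^{2\pi}F\Big(\operatorname{Re}\sum_lz_le^{il\vartheta-lr}\Big)d\vartheta$$
satisfies $H(0)\ne0$. By (3), $H$ decays exponentially as $r\to+\infty$.

There is $r_0\ge0$ with $\int_{\mathbb R^n}H(r_0+|y|^2)\,dy\ne0$. Otherwise, a second integration over $\mathbb R^n$ would give $\int_{r_0}^\infty H(r)(r-r_0)^{n-1}dr=0$ for all $r_0\ge0$. Differentiating $n$ times would give $H=0$ on $[0,\infty)$.

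Replace $z_l$ by $z_le^{-lr_0}$. The continuous function
$$\Psi(a)=\frac1{2\pi}\int_{\mathbb R^n}\int_0^{2\pi}F\Big(\operatorname{Re}\sum_laz_le^{il\vartheta-l|y|^2}\Big)d\vartheta\,dy\qquad(a\in\mathbb C)$$
then has $\Psi(1)\ne0$. Choose a smooth probability density $\nu$ on $\mathbb C$, supported close to $1$. Then $\Phi(a)=\int\Psi(\kappa a)\nu(\kappa)\,d\kappa$ is smooth on $\mathbb C\setminus\{0\}$, and $\Phi(1)\ne0$.

**Gaussian beams.** We use the standard construction along transversally reflected rays ([Ra], [KKL, Ch. 2]). It gives smooth functions $U_k(s,x;\sigma)$ on $J\times\overline\Omega$, vanishing for $x\in\partial\Omega$, with
$$\Box U_k=O(k^{-2n}),\qquad U_k=\sum_\iota(\mathfrak a_\iota+k^{-1}\mathfrak b_{\iota,k})e^{ik\phi_\iota}+O(k^{-2n}).$$
Here $\iota$ labels the straight segments $\gamma_\iota$, slightly prolonged outside $\overline\Omega$, and:

* the amplitudes are supported near these segments;
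* the $\mathfrak b_{\iota,k}$ are bounded in $C^2$, and the last remainder is measured in $C^2$;
* along the ray, $\phi_\iota=0$ and $\mathfrak a_\iota\ne0$;
* $\operatorname{Im}\phi_\iota\ge c_0|x-\gamma_\iota(s)|^2$ on the support of the amplitudes.

The phases and amplitudes come from ordinary differential equations along the ray and matching of Taylor coefficients at reflections. They are therefore smooth in $\sigma$, and all estimates are uniform on $\mathcal U$. By transversality,
$$|U_k|\le C\big(e^{-c_1k|x-\gamma(s,\sigma)|^2}+k^{-2n}\big).\tag{15}$$
Let $\mathfrak a(s,\sigma)$ be the leading amplitude on the ray, normalized by $\mathfrak a(0,\sigma)=1$. Let $\mathfrak q(s,\sigma)$ be the positive definite matrix $\frac12\nabla_x^2\operatorname{Im}\phi_\iota$ on the ray.

**The atoms.** Put
$$w=\beta(t-t_0)\operatorname{Re}\sum_l\kappa z_le^{il\vartheta}U_{lk}(t-t_0,x;\sigma),\qquad e=1_{\Omega\setminus\omega}\Box w,$$
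$$d\mu_k=k^{n/2}c(t_0,\sigma)\,\nu(\kappa)\,dt_0\,d\sigma\,d\kappa\,\frac{d\vartheta}{2\pi}.$$
These are atoms for $\mathcal V_0$, and $e=O(k^{-2n})$ by the choice of $\beta$. Estimate (15) gives (A1) with $\delta_k=Ck^{-n/2}$. Together with invariance of $d\sigma$, it gives (A2). Averaging in $\vartheta$ gives (A3).

For (A4), fix $s=t-t_0$ that is not a reflection time, and substitute $x=\gamma(s,\sigma)+k^{-1/2}y$. Only one segment contributes in the limit. The average in $\vartheta$ removes $k\operatorname{Re}\phi_\iota$, while $k\operatorname{Im}\phi_\iota\to y\cdot\mathfrak qy$. By (3), the remainder $O(k^{-2n})$ contributes $O(k^{-n/2})$. Dominated convergence gives
$$\int_Qh_k\varphi\to\int c\int_J(\det\mathfrak q)^{-1/2}\,\Phi(\beta\mathfrak a)\,\varphi(t_0+s,\gamma(s,\sigma))\,ds\,dt_0\,d\sigma.$$
Replacing $\Phi(\beta\mathfrak a)$ by $\beta\Phi(\mathfrak a)$ changes the limit by an element of $\mathcal V_0$. So the weight $\beta(\det\mathfrak q)^{-1/2}\Phi(\mathfrak a)$ works. Its value at $s=0$ is a smooth nonvanishing function of $\sigma$, which we absorb into $c$. ∎

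## 7. Localization by collisions

**Proposition 9.** *There is a neighborhood $O$ of $x_*$ such that $C_c^\infty((-\tau,\tau)\times O)\subset\mathcal V_2$.*

*Proof.* Choose $O$ and a cap $O'$ around $\theta_*$ such that $\overline{O\times O'}$ lies in the interior of $\mathcal U$.

By (4), we can choose $\chi\in C_c^\infty((-1,1))$ and $\psi\in C_c^\infty(\{y\in\mathbb R^{n-1}:|y|<1\})$ such that
$$D_*:=\iiint D\big(a_+\chi(t-s)\psi(y),\,a_-\chi(t+s)\psi(y)\big)\,dy\,ds\,dt\ne0.$$
It suffices to take them with values in $[0,1]$ and close to the indicator functions. Put
$$\psi_\pm(y)=\sum_{i=0}^{4n}(-1)^i\binom{4n}i\psi(y\mp3ie_1).$$
Each $\psi_\pm$ is the derivative $\partial_1^{4n}$ of a compactly supported smooth function. Where both are nonzero, both equal $\psi$. Also fix $\varrho\in C_c^\infty(\mathbb R)$ with integral $1$.

**Step 1: two waves traveling in opposite directions.** Fix a small $\delta>0$, and let $\varepsilon\ll\delta$. Take $t_0\in(-\tau,\tau)$ and $\sigma_0=(x_0,\theta_0)\in O\times O'$. Use orthonormal coordinates $x=(x',x_n)$, depending smoothly on $\sigma_0$, in which $x_0=0$ and $\theta_0=e_n$. Measure time from $t_0$.

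Let $\nu_\varepsilon$ be the uniform probability density on the cap $\{|\theta'|<\varepsilon,\ \theta_n>0\}$. Set
$$P_\pm(x)=\varepsilon^{-1}\psi_\pm(x'/\varepsilon)\varrho(x_n/\varepsilon),\qquad c_\pm(x,\theta)=-\Delta P_\pm(x)\,\nu_\varepsilon(\theta).$$
By Proposition 8, $g_\pm=\mathcal L_\pm[\chi(\cdot/\delta)c_\pm]$ belongs to $\mathcal V_1$. Define
$$w_\pm(t)=(-\Delta)^{-1}g_\pm(t),\qquad e_\pm=\partial_t^2w_\pm,$$
using Dirichlet conditions. The functions $w_\pm$ are smooth and compactly supported in time, with values in $H^2\cap H_0^1$. Since $\Box w_\pm-e_\pm=g_\pm$, the pairs $(w_\pm,e_\pm)$ are atoms for $\mathcal V_1$.

**Step 2: concentration.** Let $d_\pm(t,x)$ be the distance from $x$ to the arc
$$\Gamma_\pm(t)=\{\gamma(s,\sigma_0):s\in J,\ |t\mp s|\le2\delta\},$$
with $d_\pm=\infty$ if the arc is empty. We claim that
$$|w_\pm|+|e_\pm|\le C_\delta(1+d_\pm/\varepsilon)^{-4n}.\tag{16}$$

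The Dirichlet Green function $\mathcal G$ satisfies, up to the boundary [Kr],
$$|\mathcal G(x,y)|\le C|x-y|^{1-n},\qquad|\partial_y^\alpha\mathcal G(x,y)|\le C_\alpha|x-y|^{2-n-|\alpha|}\quad(|\alpha|\ge1).$$
We have
$$w_\pm(t,x)=\int c_\pm(\sigma)\int_J\chi\Big(\frac{t\mp s}\delta\Big)m(s,\sigma)\,\mathcal G(x,\gamma(s,\sigma))\,ds\,d\sigma.$$
Treat each straight segment separately, parametrized affinely by $r\in[0,1]$. Its position, time and weight are then smooth in $(r,\sigma)$. On the support of $c_\pm$, position and time differ from those of the central ray $\sigma_0$ by at most $C_0\varepsilon$. Let $d(r)$ be the distance from $x$ to the corresponding point of the central ray. Only values of $r$ with $d(r)\ge d_\pm$ contribute.

Consider first the values with $d(r)\ge2C_0\varepsilon$. The function $c_\pm$ is $\Delta\partial_1^{4n}$, in the position variable of $\sigma$, of a function with $L^1$ norm $O(\varepsilon^{5n-1})$ supported within $O(\varepsilon)$ of $\sigma_0$. Taking $C_0$ large enough to cover this support, integration by parts bounds the contribution by
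$$C_\delta\,\varepsilon^{5n-1}\int_{d(r)\ge\max(\varepsilon,d_\pm)}d(r)^{-5n}\,dr\le C_\delta(1+d_\pm/\varepsilon)^{1-5n}.$$

The remaining values occur only if $d_\pm\le2C_0\varepsilon$, and they form an interval of length $O(\varepsilon)$. Here integrate by parts once. This is justified by approximating $\mathcal G(x,\cdot)$ in $W^{1,1}$. Returning to the variable $s$, the integrand is at most
$$C_\delta\,\varepsilon^{-n-1}|x-\gamma(s,\sigma)|^{1-n},$$
with $s$ in an interval of length $O(\varepsilon)$ and $|\sigma-\sigma_0|\le C\varepsilon$.

For fixed $s$, the flow sends these $\sigma$ to points whose positions lie in a ball of radius $O(\varepsilon)$ and whose directions lie in at most two caps of radius $O(\varepsilon)$. By invariance of $d\sigma$,
$$\int|x-\gamma(s,\sigma)|^{1-n}d\sigma\le C\varepsilon^n.$$
So this contribution is $O_\delta(1)$. The same argument with $\chi''$ bounds $e_\pm$. This proves (16).

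**Step 3: the measure on atoms.** Let $0\le c\in C_c^\infty((-\tau,\tau)\times O)$. For each $(t_0,\sigma_0)$ take the three atoms with first components
$$a_+w_++a_-w_-,\qquad-a_+w_+,\qquad-a_-w_-,$$
and with the corresponding combinations of $e_\pm$. Give each the measure
$$\varepsilon^{1-n}\delta^{-2}c(t_0,x_0)\,dt_0\,dx_0\,d\theta_0/|O'|.$$
We let $\varepsilon\to0$ with $\delta$ fixed.

The three atoms sum to zero, which gives (A3). Estimate (16) gives (A1), with $\|r\|_1\le C_\delta\varepsilon^{n-1}$.

A ray that passes within a small distance $\rho$ of $x$ spends time at least $\rho$ in $B(x,2\rho)$. By invariance of $d\sigma$, the set of such $\sigma_0$ has measure $O(\rho^{n-1})$. Hence $\int(1+d_\pm/\varepsilon)^{-n}d\sigma_0\le C\varepsilon^{n-1}$, which gives (A2).

Since $F$ is odd, the sum of its values on the three atoms is $D(a_+w_+,a_-w_-)$. It remains to find the limit of this expression multiplied by $\varepsilon^{1-n}$.

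**Step 4: the waves meet only once.** For small $\delta$, the arcs $\Gamma_+(t)$ and $\Gamma_-(t)$ are disjoint whenever $|t|>2\delta$. Indeed, suppose that $\gamma(s)=\gamma(s')$, with $|s-t|\le2\delta$ and $|s'+t|\le2\delta$. Then $|s+s'|\le4\delta$. By (14) and compactness, $s$ and $s'$ are close to $0$, uniformly in $\sigma_0$. The ray is injective there. So $s=s'$, and $|t|\le2\delta$.

For fixed $|t|>2\delta$, (3) and (16) therefore give
$$\varepsilon^{1-n}\int_\Omega|D(a_+w_+,a_-w_-)|\,dx\le C\varepsilon^{1-n}\int_\Omega|w_+w_-|^{1/4}dx=O(\varepsilon).$$
The left side is also bounded uniformly in $t$ and $\varepsilon$. So these times do not contribute in the limit.

**Step 5: the collision.** For $|t|\le2\delta$, only $|s|\le3\delta$ is involved, and there the rays are straight. Let
$$\tilde w_\pm(t,x)=\iint\chi\Big(\frac{t\mp s}\delta\Big)m(s,x-s\theta,\theta)\,P_\pm(x-s\theta)\,\nu_\varepsilon(\theta)\,ds\,d\theta.$$
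The function $g_\pm$ is given by the same formula with $-\Delta P_\pm$ in place of $P_\pm$. The identity
$$\Delta(mP)=m\Delta P+2\operatorname{div}(P\nabla m)-P\Delta m$$
shows that $\Delta(\tilde w_\pm-w_\pm)=\operatorname{div}R_1+R_0$. Here $R_0$ and $R_1$ are uniformly bounded and supported within $O(\varepsilon)$ of an interior segment. The Green function bounds give $\|\tilde w_\pm-w_\pm\|_\infty\to0$. Consequently
$$w_\pm(t,\varepsilon y,s)\to\chi\Big(\frac{t\mp s}\delta\Big)m(s,\sigma_0)\,\psi_{\pm,s}(y),$$
where $\psi_{\pm,s}(y)$ is the average of $\psi_\pm(y-s\vartheta)$ over the unit ball $|\vartheta|<1$ of $\mathbb R^{n-1}$.

By (16) and dominated convergence, (A4) holds with a limit $h^\delta$. In the original coordinates it is given by
$$\int_Qh^\delta\varphi=\frac1{|O'|}\int c(t_0,x_0)\iint K_\delta(t,s,\sigma_0)\,\varphi(t_0+\delta t,x_0+\delta s\theta_0)\,dt\,ds\,dt_0\,d\sigma_0,$$
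where, with $m=m(\delta s,\sigma_0)$,
$$K_\delta=\int_{\mathbb R^{n-1}}D\big(a_+\chi(t-s)\,m\,\psi_{+,\delta s},\ a_-\chi(t+s)\,m\,\psi_{-,\delta s}\big)\,dy.$$
Thus $h^\delta\in\mathcal V_2$.

Now let $\delta\to0$. The function $D$ vanishes when either argument does. So the kernels $K_\delta$ are uniformly bounded and supported in $|t|,|s|\le1$. They converge uniformly to
$$\int D\big(a_+\chi(t-s)\psi,\,a_-\chi(t+s)\psi\big)\,dy.$$
Hence $h^\delta\to D_*c$ pointwise and boundedly. Since $D_*\ne0$ and $\mathcal V_2$ is closed, $c\in\mathcal V_2$. Nonnegative test functions span all test functions. ∎

**Proof of Theorem 1 for $n\ge2$.** By Lemma 7, the neighborhoods $O$ together with $\omega\cap\Omega$ cover an open set of full measure in $\Omega$. The number $\tau$ is the same for all of them. A partition of unity and density give $Y_\Pi\subset\mathcal V_2$. This proves (13). ∎

## 8. Dimension one

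Choose $l'\in(l_1,l_2)$ and $\tau>0$ with $l'+\tau<T/2$ and $\ell-l_2+\tau<T/2$. For functions $m$ and $c$ of one variable, write
$$[m,c](t,x)=m(x)c(t-x)-m(-x)c(t+x).$$
This function vanishes at $x=0$, and
$$\Box[m,c]=2[m',c']-[m'',c].\tag{17}$$
Let $\mathcal M_i$ be the space of $m\in C([-l_1,l_1])$ such that $1_{\{x<l_1\}}[m,c]\in\mathcal V_i$ for all $c\in C_c^\infty((-\tau,\tau))$. It is closed for $i\ge1$.

**Claim.** *If $m$ is a polynomial and $m'\in\mathcal M_i$, then $m\in\mathcal M_{i+1}$.*

Let $a,\eta\in\mathbb R$, and put $m_1=a+\eta m$ and $m_2=a_-$. Take $P\in C_c^\infty(\mathbb R)$ and set $P_\varepsilon=P((\cdot-t_0)/\varepsilon)$. Let $\beta$ be a smooth cutoff equal to $1$ on $[0,l_1]$ and supported in $[0,l')$. For $\tilde m\in\{m_1+m_2,-m_1,-m_2\}$, define
$$w=\beta(x)[\tilde m,P_\varepsilon],\qquad e=-1_{\{x<l_1\}}[\tilde m'',P_\varepsilon].$$
Give each of these three families the measure $\varepsilon^{-1}c(t_0)\,dt_0$, where $0\le c\in C_c^\infty((-\tau,\tau))$.

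By (17), they are atoms for $\mathcal V_i$ when $\varepsilon$ is small. They are bounded, supported where $|t\pm x-t_0|\le C\varepsilon$, and sum to zero. Hence (A1)–(A3) hold.

For fixed $x>0$ the incoming and reflected pulses are disjoint when $\varepsilon$ is small. So the limit in (A4) exists. Since $F$ is odd, it equals $[m_P,c]$ on $\{x<l_1\}$, where
$$m_P(x)=\int D\big(m_1(x)P(r),\,m_2P(r)\big)\,dr.$$
The rest of the limit belongs to $\mathcal V_0$. Letting $P$ tend to $1_{[0,1]}$ gives $D(a+\eta m,a_-)\in\mathcal M_{i+1}$.

Integrate in $a$ against a test function $\varphi$, and differentiate in $\eta$ at $0$. This gives
$$m\int D(a,a_-)\varphi'(a)\,da\in\mathcal M_{i+1}.$$
The function $D(\cdot,a_-)$ is not constant, since it vanishes at $0$ and not at $a_+$. So the integral is nonzero for some $\varphi$. The claim follows.

Starting from $0\in\mathcal M_0$, the claim puts every polynomial in some $\mathcal M_i$. By the Weierstrass theorem, $\overline{\bigcup\mathcal V_i}$ contains $m(x)c(t-x)$ for all $m\in C_c((0,l_1))$. It therefore contains every element of $Y$ supported in $\{x<l_1,\ |t-x|<\tau\}$. By symmetry, it also contains those supported in $\{x>l_2,\ |t-(\ell-x)|<\tau\}$.

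Choose a smooth $\mathfrak t$ equal to $x$ on $[0,l_1]$ and to $\ell-x$ on $[l_2,\ell]$, with $|\mathfrak t|+\tau<T/2$. Then (13) holds. This completes the proof of Theorem 1. ∎

## References

[AS] A. Agrachev, A. Sarychev, *Navier–Stokes equations: controllability by means of low modes forcing*, J. Math. Fluid Mech. 7 (2005).

[BLR] C. Bardos, G. Lebeau, J. Rauch, *Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary*, SIAM J. Control Optim. 30 (1992).

[BSS] M. Blair, H. Smith, C. Sogge, *Strichartz estimates for the wave equation on manifolds with boundary*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009).

[BLP] N. Burq, G. Lebeau, F. Planchon, *Global existence for energy critical waves in 3-D domains*, J. Amer. Math. Soc. 21 (2008).

[CKL] P. Cannarsa, V. Komornik, P. Loreti, *Controllability of semilinear wave equations with infinitely iterated logarithms*, Control Cybernet. 28 (1999).

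[CLM] S. Claret, J. Lemoine, A. Münch, *On the exact boundary controllability of semilinear wave equations*, arXiv:2307.12780.

[CFS] I. Cornfeld, S. Fomin, Ya. Sinai, *Ergodic Theory*, Springer, 1982.

[C] J.-M. Coron, *Control and Nonlinearity*, Amer. Math. Soc., 2007.

[CKX] J.-M. Coron, J. Krieger, S. Xiang, *Wave maps from circle to Riemannian manifold: global controllability is equivalent to homotopy*, arXiv:2509.12779.

[CLZ] Y. Cui, P. Lu, Y. Zhou, *Null controllability of damped nonlinear wave equation*, arXiv:2211.15449.

[DL] B. Dehman, G. Lebeau, *Analysis of the HUM control operator and exact controllability for semilinear waves in uniform time*, SIAM J. Control Optim. 48 (2009).

[DLZ] B. Dehman, G. Lebeau, E. Zuazua, *Stabilization and control for the subcritical semilinear wave equation*, Ann. Sci. École Norm. Sup. 36 (2003).

[DZZ] T. Duyckaerts, X. Zhang, E. Zuazua, *On the optimality of the observability inequalities for parabolic and hyperbolic systems with potentials*, Ann. Inst. H. Poincaré Anal. Non Linéaire 25 (2008).

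[FYZ] X. Fu, J. Yong, X. Zhang, *Exact controllability for multidimensional semilinear hyperbolic equations*, SIAM J. Control Optim. 46 (2007).

[JL] R. Joly, C. Laurent, *Stabilization for the semilinear wave equation with geometric control condition*, Anal. PDE 6 (2013).

[KKL] A. Katchalov, Y. Kurylev, M. Lassas, *Inverse Boundary Spectral Problems*, Chapman & Hall/CRC, 2001.

[Kr] Ju. P. Krasovskiĭ, *Isolation of singularities of the Green's function*, Math. USSR-Izv. 1 (1967).

[La] C. Laurent, *On stabilization and control for the critical Klein–Gordon equation on a 3-D compact manifold*, J. Funct. Anal. 260 (2011).

[Li] E. Lieb, *An $L^p$ bound for the Riesz and Bessel potentials of orthonormal functions*, J. Funct. Anal. 51 (1983).

[Ra] J. Ralston, *Gaussian beams and the propagation of singularities*, MAA Stud. Math. 23 (1982).

[Ru] M. Rumin, *Balanced distribution-energy inequalities and related entropy bounds*, Duke Math. J. 160 (2011).

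[Z] E. Zuazua, *Exact controllability for semilinear wave equations in one space dimension*, Ann. Inst. H. Poincaré Anal. Non Linéaire 10 (1993).
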